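\documentclass[11pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\T}{\mathbf T}
\newcommand{\E}{\mathbf E}
\newcommand{\LL}{\mathcal L}
\newcommand{\EE}{\mathcal E}
\newcommand{\CS}{\mathcal S}
\newcommand{\x}{\mathbf x}
\newcommand{\one}{\mathbf 1}
\newcommand{\FF}{\mathbf F}
\newcommand{\mm}{\mathfrak m}

\begin{document}

\title{Weak universality of the dynamical $\Phi^4_3$ model\\ without moment assumptions on the noise}
\author{Claude}
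\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Invariance principles for singular SPDEs are usually proved by expanding the solution in polynomials of the noise, which forces the noise to have many moments. We show that the dynamical $\Phi^4_3$ model needs none. The three-dimensional Allen--Cahn equation, driven by an arbitrary small symmetric i.i.d.\ noise and with a suitably tuned mass, converges at large scales to the $\Phi^4_3$ dynamics driven by \emph{Gaussian} white noise. In particular a finite variance suffices for the usual scaling limit, and noise with stable tails produces the same Gaussian limit under a different scaling. The reason is that the cubic term screens large values of the noise, an effect that is invisible at every order of perturbation theory.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The dynamical $\Phi^4_3$ model describes phase coexistence in three dimensions near a bifurcation. It is formally the solution of
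\[
\partial_t\Phi=\Delta\Phi-\Phi^3+\infty\cdot\Phi+\varkappa\,\Xi
\]
on $\R_+\times\T^3$, where $\Xi$ is Gaussian space-time white noise. Its precise meaning is given by the following result. Let $\rho$ be smooth and compactly supported with $\int\rho=1$, and set $\rho_\epsilon(t,\x)=\epsilon^{-5}\rho(t/\epsilon^2,\x/\epsilon)$. Let $K_1$ be the heat kernel multiplied by a smooth cutoff equal to one near the origin.

\begin{theorem}[Hairer \cite{Hai14}, Mourrat--Weber \cite{MW17}]\label{thm:gauss}
There are constants $C^{(1)}_\epsilon=\|K_1*\rho_\epsilon\|_{L^2}^2+O(1)$ and $C^{(2)}_\epsilon=O(|\log\epsilon|)$ with the following property. Let $\varkappa_\epsilon\to\varkappa\ge0$ and $b_\epsilon\to0$ be real numbers, and let the possibly random initial conditions converge to $\Phi_0$ in $\mathcal C^{-3/5}(\T^3)$, in probability. Then the solutions of
\begin{equation}\label{e:gauss}
\partial_t\Phi=\Delta\Phi-\Phi^3+\bigl(3\varkappa_\epsilon^2C^{(1)}_\epsilon-9\varkappa_\epsilon^4C^{(2)}_\epsilon\bigr)\Phi+\varkappa_\epsilon\,\rho_\epsilon*\Xi+b_\epsilon
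\end{equation}
converge in probability in $C([0,T],\mathcal C^{-3/5})$, for every $T$, to a limit $\Phi^\varkappa$. For $\varkappa=0$ the limit solves the deterministic equation $\partial_t\Phi=\Delta\Phi-\Phi^3$.
\end{theorem}

Convergence up to a blow-up time is \cite[Theorem~1.15]{Hai14}, and blow-up is excluded in \cite{MW17,MoW20}. The parameters $\varkappa_\epsilon$ and $b_\epsilon$ are harmless. The first multiplies each component of the model by a power of $\varkappa_\epsilon$. The second adds $b_\epsilon t$ to the heat flow of the initial condition. The fixed point of \cite[Theorem~7.8]{Hai14} is continuous in both.

How far from Gaussian may the noise be? For the multiplicative heat equation, Hairer and Pardoux \cite{HP15} asked whether it can be replaced by a field that satisfies a central limit theorem. Chandra and Shen \cite{CS17} answered this for fields with exponentially decaying cumulants of all orders, building on the treatment of the KPZ equation in \cite{HS17}. Shen and Xu \cite{SX18} obtained the corresponding result for phase coexistence models, extending the Gaussian theorem of \cite{HX18}; see also \cite{FG19,GT26}. There are now general theorems under cumulant bounds \cite{CH16,Duc21} and under a spectral gap inequality \cite{LOTT24,HSt24}. In all of these the noise has moments of every order.

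Some such assumption is built into any method that estimates polynomials of the noise. The standard scaling of $\Phi^4_3$ involves $N^5$ independent variables of typical size $N^{-1/2}$, and the cubic term stops being a perturbation near a variable of size one. Such variables are present as soon as the tail exponent is below $10$. For directed polymers the analogous exponent is $6$, and the limit does change there \cite{DZ16}. With infinite variance one is led to equations driven by L\'evy noise \cite{BCL23}. We prove that for $\Phi^4_3$ there is no threshold of either kind.

Let $\T^3_N=(\R/N\Z)^3$ and divide $\R_+\times\T_N^3$ into unit cells $Q_z=z+[0,1)^4$. For smooth $\Phi_0$ we consider
\begin{equation}\label{e:micro}
\partial_tU=\Delta U-U^3+mU+\zeta,\qquad \zeta=\sum_z\omega_z\one_{Q_z},\qquad U(0,\x)=N^{-1}\Phi_0(\x/N).
\end{equation}
Since $\zeta$ is locally bounded, this equation has a unique global solution. The strength of the limiting noise is determined by the response to a single cell. For $a\in\R$ let $u^a$ solve $\partial_tu=\Delta u-u^3+a\one_{Q_0}$ on $\R_+\times\R^3$ with $u(0)=0$, and set
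\begin{equation}\label{e:M}
M(a)=\lim_{t\to\infty}\int_{\R^3}u^a(t,\x)\,d\x .
\end{equation}
The function $M$ is odd, nondecreasing and \emph{bounded}, and $M(a)\sim a$ as $a\to0$ (Lemma~\ref{lem:M}). Our main result is the following.

\begin{theorem}\label{thm:main}
Let $N\to\infty$ along powers of two. For each $N$ let the $\omega_z$ be i.i.d.\ with a symmetric law, which may depend on $N$, and suppose that
\begin{equation}\label{e:hyp}
N\,\E M(\omega_0)^2\longrightarrow\varkappa^2\in[0,\infty).
\end{equation}
Then there are constants $m=m_N\to0$, depending only on $N$ and on this law, such that for every smooth $\Phi_0$ the solution of \eqref{e:micro} satisfies
\[
N\,\vartheta\bigl(U(N^2t,N\x)\bigr)\longrightarrow\Phi^\varkappa(t,\x),\qquad \vartheta(u)=\max(-1,\min(u,1)).
\]
The convergence holds in law, jointly for the pairings with any finite family of functions in $C_c^\infty((0,\infty)\times\T^3)$. If $\sup_N\E|\omega_0|^{2/3}<\infty$, the same is true with $\vartheta(u)=u$.
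\end{theorem}

Condition \eqref{e:hyp} only fixes the scale of observation, as the next statement shows.

\begin{corollary}\label{cor:main}
Let $\omega_0=\lambda_N\omega^*$, where $\omega^*$ is a fixed symmetric random variable that is not almost surely zero. For any $\varkappa>0$ one can choose $\lambda_N\to0$ so that Theorem~\ref{thm:main} applies. In particular:
\begin{enumerate}
\item If $\E(\omega^*)^2=1$, it applies with $\lambda_N=N^{-1/2}$ and $\varkappa=1$.
\item If $\mathbf P(|\omega^*|>a)\sim a^{-\alpha}$ with $\alpha\in(0,2)$, it applies with $\lambda_N=N^{-1/\alpha}$ and
\[
\varkappa^2=\alpha\int_0^\infty M(a)^2a^{-1-\alpha}\,da\in(0,\infty).
\]
\item If $\omega^*$ is $\alpha$-stable with $\alpha\in(0,2)$ and $\lambda_N=N^{2-5/\alpha}$, it applies with $\varkappa=0$.
\end{enumerate}
\end{corollary}

The first item is a central limit theorem for $\Phi^4_3$ under the hypothesis of the classical one. In the second the limit is driven by Gaussian noise, although $\zeta$ itself has no Gaussian scaling limit. In the third, the rescaled noise $N^3\zeta(N^2t,N\x)$ is exactly the cell average of $\alpha$-stable white noise of fixed intensity. This is the natural candidate for a L\'evy-driven $\Phi^4_3$ model, and with the mass $m_N$ its limit is deterministic.

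\begin{remark}
The truncation $\vartheta$ acts at the macroscopic height $N$. It removes the spikes, of size about $|\omega_z|^{1/3}$, that $U$ has next to the largest values of the noise. We make no claim of convergence in H\"older spaces, and we do not treat asymmetric laws. The mass $m_N$ is obtained from a finite recursion and a scalar fixed point, not in closed form.
\end{remark}

\subsection{Moment estimates when the noise has no moments}

Choose an intermediate length $r\approx N^{2/5}$. Below this scale we expand nothing. We write $U=\psi+Y[\psi]$, where $Y[\psi]$ solves exactly a dissipative equation that contains $\zeta$ and relaxes on scale $r$. The equation left for $\psi$ is \eqref{e:gauss}, perturbed by a nonlocal random functional $\EE[\psi]$. This functional is bounded uniformly in $\zeta$, so it has all moments. We show that it is also polynomially small, provided the Gaussian noise is coupled to the variables $M(\omega_z)$ and not to the $\omega_z$.

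We then prove that any such perturbation is irrelevant once the mass is retuned. We follow its effect up to a scale $L$ slightly below $N$, where it has become a uniformly negligible forcing. The comparison principle is used twice: once to trap $U$ between two truncated expansions, and once to trap these between two solutions of \eqref{e:gauss}.

The effective forces that we use between the scales $r$ and $L$ are due to Kupiainen \cite{Kup16} and Duch \cite{Duc21}. The order of the induction and the fixing of counterterms at the last scale are taken from \cite{Duc21}, and truncated flows appear for example in \cite{CF24}. Screening by absorption is classical for deterministic equations: it rests on the Keller--Osserman bound, and is related to the results of Brezis--Friedman \cite{BF83} and Gmira--V\'eron \cite{GV84}. The maximum principle was used for $\Phi^4_3$ in \cite{MoW20}.

Section~\ref{sec:forces} sets up the effective forces. Section~\ref{sec:bounds} proves moment bounds for them under an abstract assumption on $\EE$. Section~\ref{sec:app} verifies this assumption for \eqref{e:micro} and proves the results stated above.

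\section{Effective forces}\label{sec:forces}

\subsection{Scales and notation}

We write $x=(t,\x)$ and $|x|=|t|^{1/2}+|\x|$, and for a multi-index $k$ we put $|k|=2k_0+k_1+k_2+k_3$. A \emph{box of size $\ell$} is a ball of radius $\ell$ for this distance. Its volume is of order $\ell^5$. Functions on $\R\times\T^3_N$ are identified with periodic functions.

Let $\LL=\partial_t-\Delta$ and let $G$ be the heat kernel. Let $K_\ell$ be $G$ multiplied by a smooth cutoff at scale $\ell$ that is even in each coordinate, equals one near the origin and is supported in $\{|x|\le\ell\}$. Then
\[
\LL K_\ell=\delta_0-\rho_\ell,\qquad G=K_\ell+G*\rho_\ell,
\]
where $\rho_\ell$ is the rescaling of a fixed smooth function $\rho$ of integral one, supported in $\{t\ge0,\,|x|\le1\}$. We use this $\rho$ in Theorem~\ref{thm:gauss}.

Fix powers of two
\[
\ell_*\asymp N^{3/10},\qquad r\asymp N^{2/5},\qquad \ell_0\asymp r\log^2N,\qquad L\asymp N^{1-1/10000},
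\]
and set $\ell_j=2^j\ell_0$ for $0\le j\le J$, where $\ell_J=L$. Our small parameters are
\[
g_j=(\ell_j/N)^{1/2},\qquad \eta=N^{-1/1000},\qquad \gamma=(L/N)^{1/3}.
\]
Note that $g_j\le\gamma$ and $\eta\le\gamma$. Fix an integer $D$, independent of $N$, with $\gamma^D\le N^{-6}$. Fix also an integer $T$. The \emph{slab} is the set $\{0<t<(T+1)N^2\}$, and $\one$ is its indicator. Constants may depend on $T$ and $\Phi_0$.

For a random variable $X$ we write $X\prec A$ if $\|X\|_{L^p}\le C_{p,\kappa}N^\kappa A$ for all $p<\infty$ and $\kappa>0$. This relation is preserved by products, by sums of $O(\log N)$ terms, and by maxima of $N^{O(1)}$ terms. A quantity is \emph{negligible} if it is $O(N^{-q})$ for every $q$.

\subsection{Local forces}

Divide $\R_+\times\T_N^3$ into \emph{blocks}, the translates of $[0,\ell_*^2)\times[0,\ell_*)^3$. All randomness is carried by i.i.d.\ variables attached to the blocks. We assume that their joint law is invariant under the coordinate reflections of space, and under an involution that we call the \emph{sign change}. These variables determine a white noise $W$ on $\{t>0\}$ with variance $\sigma^2\le C/N$. It is local, transforms naturally under translations and reflections, and is odd under the sign change.

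\begin{definition}
An \emph{$n$-linear force} is a random $n$-linear map $H$ that sends bounded functions $\varphi_1,\dots,\varphi_n$ to a bounded function supported in the slab, whose value at time $t$ depends only on the $\varphi_i$ up to time $t$. It is \emph{local at scale $\ell$} if:
\begin{enumerate}
\item its value at $x$ depends only on the $\varphi_i$ and the block variables within distance $C\ell$ of $x$;
\item it is equivariant under the coordinate reflections and, at distance at least $C\ell$ from the ends of the slab, under translations by $\ell_0^2\Z\times\ell_0\Z^3$;
\item the sign change multiplies it by $(-1)^{n+1}$.
\end{enumerate}
A real number $a$ is identified with the force $\varphi\mapsto a\one\varphi$.
\end{definition}

We use dimensionless norms. For inputs we set $|\varphi|_\ell=\max_{|k|\le10}\ell^{1+|k|}\|\partial^k\varphi\|_\infty$. A \emph{test function at scale $\ell$} is a function $\chi$ supported in a box of size $\ell$ with $|\chi|_\ell\le\ell^{-1}$. For forces we set
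\[
\|H\|_{\ell}=\sup\bigl|\langle H[\varphi_1,\dots,\varphi_n],\chi\rangle\bigr|,
\]
the supremum being over these $\chi$ and over $|\varphi_i|_\ell\le1$.

Let $G_0=K_{\ell_0}$ and $G_j=K_{\ell_j}-K_{\ell_{j-1}}$ for $1\le j\le J$. For $j\ge1$ we write $|\cdot|_{(j)}=|\cdot|_{\ell_j}$ and $\|\cdot\|_{(j)}=\|\cdot\|_{\ell_j}$. Since $G_0$ is singular, the case $j=0$ is different. We put $|\varphi|_{(0)}=\ell_0\|\varphi\|_\infty$, and we define $\|\cdot\|_{(0)}$ using inputs with $|\varphi_i|_{(0)}\le1$ and allowing the additional test functions $\ell_0G_0(x-\cdot)$. Thus $\|H\|_{\ell_0}\le\|H\|_{(0)}$. Viewing a function $f$ as a $0$-linear force, we have
\begin{equation}\label{e:schauder}
|G_i*f|_{(j)}\le C\,(\ell_j/\ell_i)\,\|f\|_{(i)},\qquad 0\le j\le i\le J.
\end{equation}

\subsection{The flow}

Let $\bar\xi=\rho_r*W$. Let $N^2\bar m$ be the coefficient of $\Phi$ in \eqref{e:gauss} for $\epsilon=r/N$ and $\varkappa_\epsilon^2=N\sigma^2$. By scaling, and because $\int_{|x|\ge\ell}|x|^{-6}dx\asymp\ell^{-1}$,
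\begin{equation}\label{e:mbar}
\bar m\prec(Nr)^{-1},\qquad \bar m-3\sigma^2\|K_{\ell_j}*\rho_r\|_{L^2}^2\prec(N\ell_j)^{-1}.
\end{equation}
Given $n$-linear forces $\EE^{(n)}$ for $0\le n\le D$, and constants $m_{k,e}$, define
\begin{equation}\label{e:F}
F[\varphi]=\one\,\bigl(\mathsf s\,\bar\xi+\mathsf s^2\bar m\varphi-\varphi^3\bigr)+\mathsf e\Bigl(\mathsf s\,\EE^{(0)}+\sum_{n=1}^D\EE^{(n)}[\varphi,\dots,\varphi]\Bigr)+\sum_{k,e}\mathsf s^k\mathsf e^e\,m_{k,e}\one\varphi .
\end{equation}
The last sum is over $0\le k\le3$ and $e\ge1$ with $1+k+e\le D$. The formal variables $\mathsf s$ and $\mathsf e$ count noises and perturbations, and will eventually be set to one. We write $\bar F$ for $F$ with $\mathsf e=0$.

The effective forces are the formal power series in $(\varphi,\mathsf s,\mathsf e)$ defined by $F_0=F$ and
\begin{equation}\label{e:flow}
F_{j+1}[\varphi]=F_j\bigl[\varphi+G_j*F_{j+1}[\varphi]\bigr],\qquad 0\le j\le J.
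\end{equation}
For $\tau=(n,k,e)$ let $F_j^\tau$ be the $n$-linear coefficient of $\mathsf s^k\mathsf e^e$, and put $|\tau|=n+k+e$. The coefficients with $n=k=0$ vanish, as does $F_j^{(1,0,0)}$. By \eqref{e:flow}, the increment $\Delta_j^\tau=F_{j+1}^\tau-F_j^\tau$ is a finite sum of terms
\begin{equation}\label{e:terms}
F_j^{\tau_0}\bigl[\varphi,\dots,\varphi,\,G_j*F_{j+1}^{\tau_1}[\varphi],\dots,G_j*F_{j+1}^{\tau_l}[\varphi]\bigr],\qquad l\ge1,
\end{equation}
in which the $k_i$ add up to $k$, the $e_i$ add up to $e$, and $|\tau|=|\tau_0|+\sum_{i\ge1}(|\tau_i|-1)$.

Order the indices by increasing $|\tau|$ and then by decreasing $n$. Since $|\tau_0|\ge2$, we have $|\tau_i|<|\tau|$ for $i\ge1$. Moreover $|\tau_0|=|\tau|$ only if all the other $\tau_i$ equal $(0,1,0)$, and then $n_0>n$. So all indices in \eqref{e:terms} precede $\tau$, and the recursion is well defined. By induction, if the $\EE^{(n)}$ are local at scale $\ell_0$, then $\Delta_j^\tau$ is local at scale $\ell_j$. Iterating \eqref{e:flow} also gives
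\begin{equation}\label{e:flow2}
F_{J+1}[\varphi]=F_j\Bigl[\varphi+\sum_{i=j}^JG_i*F_{J+1}[\varphi]\Bigr],\qquad 0\le j\le J.
\end{equation}

\section{Multiscale moment bounds}\label{sec:bounds}

This section does not use equation \eqref{e:micro}. It applies to any perturbation satisfying the following assumption.

\begin{assumption}\label{ass}
The forces $\EE^{(n)}$ are local at scale $\ell_0$, and
\[
\|\EE^{(0)}\|_{(0)}\prec\eta\,g_0,\qquad \|\EE^{(n)}\|_{(0)}\prec N^{-1/30}\quad(1\le n\le D).
\]
For $n\ge1$ the norm of $\EE^{(n)}$ as a multilinear map on $L^\infty$ is at most $Cr^{n-3}$.
\end{assumption}

\subsection{Averaging of local forces}

For $\ell=\ell_i$ let $(\phi_y)$, $y\in\ell^2\Z\times\ell\Z^3$, be a partition of unity made of translates of one smooth bump at scale $\ell$, even in each spatial coordinate. For a linear force $H$ that is local at scale $\ell$, set
\[
\mm(H)=\ell^{-5}\,\E\langle H[1],\phi_y\rangle ,
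\]
with $y$ far from the ends of the slab. This number depends neither on $y$ nor on $T$.

\begin{lemma}\label{lem:avg}
Let $H$ be $n$-linear and local at scale $\ell=\ell_i$, with $\|H\|_\ell\prec B$. Let $\ell\le\ell'\le L$ and $\lambda=\ell/\ell'$. Then
\begin{equation}\label{e:avg}
\|H\|_{\ell'}\prec\lambda^{n-3}B,\qquad \|H-\E H\|_{\ell'}\prec\lambda^{n-1/2}B .
\end{equation}
If $n$ is even then $\E H=0$. If $n=1$ then $\mm(H)\prec\ell^{-2}B$ and $\|\E H-\mm(H)\|_{\ell'}\prec B$.
\end{lemma}

\begin{proof}
Let $|\varphi_a|_{\ell'}\le1$ and let $\chi$ be a test function at scale $\ell'$. Then $|\varphi_a|_\ell\le\lambda$ and $|\chi\phi_y|_\ell\le C\lambda^2\ell^{-1}$. So each of the $O(\lambda^{-5})$ nonzero terms $\langle H[\varphi_1,\dots,\varphi_n],\chi\phi_y\rangle$ is at most $C\lambda^{n+2}\|H\|_\ell$. This proves the first bound.

For fixed deterministic arguments these terms have a bounded range of dependence in the lattice of points $y$. After centring, their sum is therefore $\prec\lambda^{-5/2}\lambda^{n+2}B$, by the Marcinkiewicz--Zygmund inequality.

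It remains to take the supremum over the arguments. By locality we may cut them off to one of $N^{O(1)}$ boxes of size $C\ell'$ and expand them in Fourier series there. The coefficients are absolutely summable, since we control ten derivatives in parabolic dimension five. Split each series smoothly at frequency $1/\ell$. There are $N^{O(1)}$ low modes, and each obeys the same bounds at scale $\ell$ as the original argument, so the previous paragraph applies to them simultaneously. The high-frequency part has a norm at scale $\ell$ that is smaller by a factor $\lambda^9$, and for it the first bound suffices. This proves \eqref{e:avg}.

For even $n$ the sign change gives $\E H=0$. Let $n=1$. The bound on $\mm(H)$ is immediate. After subtracting this constant we may assume $\mm(H)=0$. For $y$ far from the ends of the slab, expand $\varphi$ and $\chi$ around $y$ in $\E\langle H[\varphi],\chi\phi_y\rangle$. The term of order zero vanishes because $\mm(H)=0$. The terms of first order in space vanish by reflection about $y$. The rest gains a factor $\lambda^2$ and is $\prec\lambda^5B$. The remaining $O(\lambda^{-3})$ points $y$ contribute $\prec\lambda^3B$ each. The sum is $\prec B$.
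\end{proof}

\subsection{Bounds on the effective forces}

\begin{theorem}\label{thm:flow}
Under Assumption~\ref{ass} one can choose the constants $m_{k,e}$ so that, for all $\tau=(n,k,e)$ with $|\tau|\le D$ and all $0\le j\le J$,
\begin{equation}\label{e:bound}
\|F_j^\tau\|_{(j)}+\|F_{j+1}^\tau\|_{(j)}\prec g_j^k\,\eta^e .
\end{equation}
They satisfy $m_{k,e}\prec g_0^k\eta^e\ell_0^{-2}$ and $m_{k,e}\prec N^{-1/30}r^{-2}$.
\end{theorem}

\begin{proof}
We argue by induction on $\tau$. By \eqref{e:terms}, \eqref{e:schauder} and the induction hypothesis,
\begin{equation}\label{e:Delta}
\|\Delta_i^\tau\|_{(i)}\prec g_i^k\eta^e,\qquad 0\le i\le J.
\end{equation}
So it is enough to bound $F_j^\tau$. Write $m_\tau=m_{k,e}$ if $n=1$, $k\le3$ and $e\ge1$, and $m_\tau=0$ otherwise. Put $\Delta_{-1}^\tau=F_0^\tau-m_\tau$, with the convention that the index $-1$ has the same scale and norm as the index $0$. Then \eqref{e:Delta} also holds for $i=-1$. This follows from Assumption~\ref{ass}, \eqref{e:mbar} and the Gaussian bound $\|\one\bar\xi\|_\infty\prec N^{-1/2}r^{-5/2}$. We have
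\[
F_j^\tau=m_\tau+\sum_{-1\le i<j}\Delta_i^\tau ,
\]
and none of the $\Delta_i^\tau$ involves $m_\tau$.

Let $j\ge1$ and $\lambda=\ell_i/\ell_j$, so that $g_i^k=\lambda^{k/2}g_j^k$. If $n\ge3$, the first bound in \eqref{e:avg} shows that each summand is $\prec g_j^k\eta^e$. For any $n$, the second bound in \eqref{e:avg} gives
\[
\|\Delta_i^\tau-\E\Delta_i^\tau\|_{(j)}\prec\lambda^{n+k/2-1/2}g_j^k\eta^e\le g_j^k\eta^e,
\]
because $n+k\ge1$. This settles $n=0$ and $n=2$, where the means vanish.

For $n=1$, Lemma~\ref{lem:avg} leaves us with the constant
\[
A_j=m_\tau+\sum_{i<j}\mm(\Delta_i^\tau),\qquad\text{where}\quad \mm(\Delta_i^\tau)\prec g_i^k\eta^e\ell_i^{-2},
\]
and we need $A_j\prec g_j^k\eta^e\ell_j^{-2}$. The quantity $g_i^k\ell_i^{-2}$ is proportional to $\ell_i^{k/2-2}$. There are three cases.
\begin{itemize}
\item If $k\ge4$, it is nondecreasing in $i$ and the bound follows.
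\item If $k\le3$ and $e\ge1$, we \emph{define} $m_\tau=-\sum_{i=-1}^J\mm(\Delta_i^\tau)$. Then $A_j=-\sum_{i\ge j}\mm(\Delta_i^\tau)$ obeys the bound, and $m_\tau\prec g_0^k\eta^e\ell_0^{-2}$.
\item If $k\le3$ and $e=0$, then $k=2$, since $\bar F$ is odd in $(\varphi,\mathsf s)$. Here $F_j^\tau[\varphi]=\one\bigl(\bar m-3(K_{\ell_{j-1}}*\one\bar\xi)^2\bigr)\varphi$. So $A_j=\bar m-3\sigma^2\|K_{\ell_{j-1}}*\rho_r\|_{L^2}^2$, and \eqref{e:mbar} is the required bound.
\end{itemize}
For $j=0$, \eqref{e:bound} follows from the bounds on $\Delta_{-1}^\tau$ and $m_\tau$. This completes the induction.

For $k\ge1$ the last assertion follows from $g_0\prec N^{-3/10}$. The coefficients with $k=0$ do not involve $\EE^{(0)}$, so for them the same induction runs with $N^{-1/30}$ in place of $\eta$.
\end{proof}

\subsection{Approximate solutions}

From now on $\mathsf s=\mathsf e=1$. Let $\FF=\sum_{|\tau|\le D}F_{J+1}^\tau$, and let $\bar\FF$ be the part of this sum with $e=0$.

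\begin{proposition}\label{prop:approx}
For every $C_0$ there is a random variable $\Lambda\prec1$ with the following property. If $|\varphi|_L\le C_0\gamma$, then $\psi=\varphi+K_L*\FF[\varphi]$ and $\bar\psi=\varphi+K_L*\bar\FF[\varphi]$ satisfy
\begin{gather}
\|\FF[\varphi]-\bar\FF[\varphi]\|_{L}\le\Lambda\eta,\qquad \|\psi\|_\infty\le\Lambda N^{-0.69},\label{e:approx1}\\
\|F[\psi]-\FF[\varphi]\|_\infty+\|\bar F[\bar\psi]-\bar\FF[\varphi]\|_\infty\le\Lambda N^{-6}.\label{e:approx2}
\end{gather}
\end{proposition}

\begin{proof}
The first bound is \eqref{e:bound} with $j=J$. Put $f^\tau=F^\tau_{J+1}[\varphi,\dots,\varphi]$. We claim that, uniformly in $\varphi$,
\[
\|f^\tau\|_{(j)}\prec\gamma^{|\tau|}(\ell_j/L)^{1/2},\qquad 0\le j\le J.
\]
To see this, expand \eqref{e:flow2} and use induction on $|\tau|$. The inputs satisfy $|\varphi|_{(j)}\le C\gamma\ell_j/L$ and, by \eqref{e:schauder}, $|G_i*f^{\tau'}|_{(j)}\prec\gamma^{|\tau'|}(\ell_j/L)^{1/2}$ for $i\ge j$. The coefficient satisfies $\|F_j^{\tau_0}\|_{(j)}\prec\gamma^{k_0+e_0}(\ell_j/L)^{k_0/2}$. Since $n_0+k_0\ge1$, the claim follows.

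Summing \eqref{e:schauder} over scales gives $\|K_L*f^\tau\|_\infty\prec\gamma^{|\tau|}(\ell_0L)^{-1/2}$, which implies the bound on $\psi$.

Finally, expand $F[\psi]$ by multilinearity. By \eqref{e:flow2} with $j=0$, the terms of order at most $D$ add up to $\FF[\varphi]$. Each of the finitely many other terms has the form $F_0^{\tau_0}[\cdots]$ with $n_0\ge1$. On inputs of supremum norm $\ell_0^{-1}$, this coefficient is $\prec\gamma^{k_0+e_0-1}$ in supremum norm. We lose one power of $\gamma$ because the $\EE^{(n)}$ are not small pointwise. Hence these terms are $\prec\gamma^D$. The proof for $\bar F$ is the same.
\end{proof}

\section{Application: universality for arbitrary symmetric noise}\label{sec:app}

For a union of cells $A$, let $A^+$ be the union of all cells that touch $A$, including cells at negative times. We put $\mu(a)=|a|\wedge1$, $\mu_z=\mu(\omega_z)$ and $\sigma^2=\E M(\omega_0)^2$. Let $G^\alpha=e^{-\alpha t}G$ and
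\[
\Gamma_z(x)=(1+|x-z|)^{-3}e^{-c|x-z|/r},
\]
where $c>0$ may decrease from line to line. Note that $\int\Gamma_z\le Cr^2$ and $\int\Gamma_z^2\le C$.

\subsection{Screening}

\begin{lemma}\label{lem:screen}
Suppose that $w(0)=0$ and $(\LL+V)w=a\one_{Q_z}$, where $V\ge\alpha+cw^2$ and $\alpha\in[0,1]$. Then
\[
|w|\wedge1\le C\mu(a)\,G^\alpha*\one_{Q_z^{++}} .
\]
The truncation on the left can be omitted outside $Q_z^+$, and everywhere if $|a|\le1$.
\end{lemma}

\begin{proof}
For $|a|\le1$ this follows from $|w|\le|a|G^\alpha*\one_{Q_z}$. In general Lemma~\ref{lem:max}(a) gives $|w|\le C$ outside $Q_z^+$, and we apply Lemma~\ref{lem:max}(b) to $|w|\wedge C$ and the set $Q_z^+$.
\end{proof}

\begin{lemma}\label{lem:M}
The function $M$ is odd, nondecreasing and $1$-Lipschitz. It satisfies $|M(a)|\asymp\mu(a)$, and $M(a)/a\to1$ as $a\to0$. For $t\ge3$,
\begin{equation}\label{e:relax}
\|u^a(t)-M(a)(G*\one_{Q_0})(t)\|_{L^1(\R^3)}\le C\mu(a)\,t^{-1/2}.
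\end{equation}
\end{lemma}

\begin{proof}
For $t\ge3$ we have $|u^a|\le C\mu(a)G*\one_{Q_0^{++}}$ by Lemma~\ref{lem:screen}. So the limit \eqref{e:M} exists and $|M(a)|\le C\mu(a)$. Moreover $\int|u^a(s,\x)|^3(\sqrt s+|\x|)\,d\x\le C\mu(a)s^{-5/2}$. Now \eqref{e:relax} follows from Duhamel's formula started at time $3$ and the estimate
\[
\Bigl\|e^{(t-s)\Delta}f-G(t)\int f\Bigr\|_{L^1}\le Ct^{-1/2}\int|f|\,(\sqrt s+|\x|)\,d\x .
\]
By comparison, $0\le u^a-u^{a'}\le(a-a')G*\one_{Q_0}$ for $a\ge a'$. For $0<a\le1$ we have $(u^a)^2\le Ca^2(1+t)^{-3}$, so $e^{-Ca^2}\le M(a)/a\le1$. The remaining claims follow.
\end{proof}

In particular \eqref{e:hyp} gives $\E\mu_z^2\le C/N$. Let $\xi=\sum_zM(\omega_z)\one_{Q_z}$ be the screened noise. We now construct the block variables of Section~\ref{sec:forces}.

In each block, couple the integral of $\xi$ with the integral of a white noise $W$ of variance $\sigma^2$ by the quantile coupling. Given these two integrals, sample the $\omega_z$ and $W$ in the block independently. Do this independently in different blocks. The resulting law is invariant under reflections and under the sign change $(\omega,W)\mapsto(-\omega,-W)$.

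\begin{lemma}\label{lem:couple}
One has $\|\one\,\rho_r*(\xi-W)\|_\infty\prec N^{-1/12}N^{-1/2}r^{-5/2}$.
\end{lemma}

\begin{proof}
Let $X$ be the integral of $\xi-W$ over a block and $B=(\ell_*^5/N)^{1/2}\asymp N^{1/4}$. Since $M$ is bounded, the $L^1$ Berry--Esseen bound \cite[Corollary~4.2]{CGS11} gives $\|X\|_{L^1}\le C$. Rosenthal's inequality gives $\|X\|_{L^p}\le C_pB$. By interpolation $\|X\|_{L^2}\le CB^{2/3}$.

Replace $\rho_r(x-\cdot)$ by its mean on each of the $O(N^{1/2})$ blocks that it meets. By Rosenthal's inequality, the resulting sum is bounded in $L^p$, $p\ge4$, by $C_p(B^{-1/3}+N^{-1/8})N^{-1/2}r^{-5/2}$. The error made in the replacement is bounded in $L^p$ by $C_p\bigl((\ell_*/r)N^{-1/2}r^{-5/2}+r^{-5}\bigr)$. The same estimates hold for the scaled derivatives of $\rho_r$, which allows us to take the supremum over $x$.
\end{proof}

\subsection{Renormalization below the intermediate scale}

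Let $\theta$ be smooth, odd, nondecreasing and bounded, with bounded derivatives and $\theta'\le1$. We require $\theta(y)=y$ for $|y|\le y_*$, where the constant $y_*\ge1$ is fixed in Lemma~\ref{lem:Y}(a). Set
\[
Z=K_r*\xi,\qquad h=r^{-2}Z-\rho_r*\xi,\qquad\text{so that}\quad(\LL+r^{-2})Z=\xi+h,\quad |h|\le C .
\]
Let $|m|\le N^{-1/40}r^{-2}$. All estimates below are uniform in $m$. For $\|\varphi\|_\infty\le1/r$ we define $Y[\varphi]$ by $Y(0)=0$ and
\begin{equation}\label{e:Y}
\LL Y+\mathcal N(\varphi,Y)=\zeta+h,\qquad \mathcal N(\varphi,y)=(\varphi+y)^3-\varphi^3+r^{-2}\theta(y)-my ,
\end{equation}
and we put
\[
\EE[\varphi]=\rho_r*(\xi-W)+r^{-2}\bigl(\theta(Y[\varphi])-Z\bigr).
\]
Adding the two equations shows that, for any function $b$,
\begin{equation}\label{e:split}
\LL\psi=\bar\xi-\psi^3+m\psi+\EE[\psi]+b\quad\Longrightarrow\quad U=\psi+Y[\psi]\ \text{ solves }\ \LL U=-U^3+mU+\zeta+b .
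\end{equation}

Considering $|y|\le y_*$ and $|y|>y_*$ separately, we find $\partial_y\mathcal N\ge c(r^{-2}+y^2)$. Hence
\begin{equation}\label{e:diss}
\mathcal N(\varphi,y)-\mathcal N(\varphi,y')=V\,(y-y'),\qquad V\ge c\,(r^{-2}+y^2+y'^2).
\end{equation}
We write $Y_0=Y[0]$. A superscript $z$ means that $\omega_z$ has been replaced by $0$, and we abbreviate $Y_0^z$ to $Y^z$. The set of spikes and the density of defects are
\[
\CS=\bigcup_{|\omega_z|>1}Q_z^+,\qquad q=\theta(Y_0)^2+\one_{\CS^+}.
\]
Finally, on each cell $Q_z$ we define $Y^{\rm loc}[\varphi]$ by solving \eqref{e:Y} with $\omega$ and $\varphi$ replaced by zero on all cells $Q_{z'}$ with $|z'-z|>\ell_0$.

\begin{lemma}\label{lem:Y}
The following hold for every realization of the noise.
\begin{itemize}
\item[(a)] On $Q_z$ one has $|Y[\varphi]|\le C\bigl(1+\max_{Q_{z'}\subset Q_z^+}|\omega_{z'}|^{1/3}\bigr)$, with $C$ independent of $\theta$. In particular we can fix $y_*$ so that $|Y[\varphi]|\le y_*$ outside $\CS$.
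\item[(b)] The map $\varphi\mapsto Y[\varphi]$ is smooth on $L^\infty$, and its $n$-th derivative has norm at most $C_nr^{n-1}$ for $n\ge1$. The same holds for $Y^{\rm loc}$.
\item[(c)] $Y[\varphi]-Y^{\rm loc}[\varphi]$ is negligible, uniformly in $\varphi$.
\item[(d)] $|Y_0-Y^z|\wedge1\le C\mu_z\Gamma_z$. The truncation can be omitted outside $Q_z^+$.
\item[(e)] $r\,|Y[\varphi]-Y_0|\le C\,\Pi$, where $\Pi=1\wedge G^{cr^{-2}}*(r^{-1}\sqrt q+q)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Where $Y>0$ we have $\LL Y\le-\frac12Y^3+C+|\zeta|$, and symmetrically where $Y<0$. Apply Lemma~\ref{lem:max}(a).

(b) Differentiate \eqref{e:Y} in directions of supremum norm at most $1/r$, and suppose that the derivatives of order less than $n$ are $O(1/r)$. The $n$-th derivative solves a linear equation with potential $V=\partial_y\mathcal N$. Its source is bounded by $C(r^{-1}Y^2+r^{-2}|Y|+r^{-3})\le Cr^{-1}V$. By the maximum principle this derivative is also $O(1/r)$.

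(c) Within distance $\ell_0/2$ of $z$, the difference $w$ satisfies $\LL|w|+c(r^{-2}+w^2)|w|\le0$, by \eqref{e:diss}. Lemma~\ref{lem:max}(a) gives $|w|\le C$ within distance $\ell_0/3$. Comparison with exponential barriers for $\LL+cr^{-2}$ then gives $|w|\le Ce^{-c\ell_0/r}$ on $Q_z$.

(d) Let $Y'$ solve \eqref{e:Y} with $\varphi=0$ and right-hand side $\zeta+h^z$. Lemma~\ref{lem:screen} applies to $Y'-Y^z$ with $\alpha=cr^{-2}$. Furthermore $|h-h^z|\le C\mu_zr^{-2}\Gamma_z$, so that $|Y_0-Y'|\le G^{cr^{-2}}*|h-h^z|\le C\mu_z\Gamma_z$.

(e) The difference solves $(\LL+V)w=-3\varphi Y_0(\varphi+Y_0)$, with $V$ as in \eqref{e:diss}. Outside $\CS$ the source is at most $Cr^{-1}(r^{-1}\sqrt q+q)$. On $\CS$ it is at most $Cr^{-1}V$. The solution of $(\LL+V)w=V\one_\CS$ lies in $[0,1]$, so it is at most $CG^{cr^{-2}}*\one_{\CS^+}$ by Lemma~\ref{lem:max}(b). The bound $r|w|\le C$ follows from (b).
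\end{proof}

Let $\EE^{\rm loc}$ be $\one\EE$ with $Y$ replaced by $Y^{\rm loc}$, and let $\EE^{(n)}$ be its Taylor coefficients at $\varphi=0$. They are local at scale $\ell_0$. By (b) and (c) they satisfy the last condition in Assumption~\ref{ass}, and on the slab
\begin{equation}\label{e:taylor}
\Bigl|\EE[\varphi]-\sum_{n=0}^D\EE^{(n)}[\varphi,\dots,\varphi]\Bigr|\le Cr^{-3}(r\|\varphi\|_\infty)^{D+1}+N^{-6}.
\end{equation}

\subsection{Moment bounds}

All boxes in this subsection are intersected with the slab when we integrate or sum over them.

\begin{lemma}\label{lem:dilute}
One has $\E\,\theta(Y_0(x))^2\le C/N$. For every box $B$ of size at least $r$,
\[
\int_Bq+\sum_{z\in B}\mu_z^2\prec|B|/N .
\]
\end{lemma}

\begin{proof}
By symmetry $\theta(Y_0(x))$ is centred. The first bound follows from Lemma~\ref{lem:conc} with $p=2$ and Lemma~\ref{lem:Y}(d). Apply Lemma~\ref{lem:conc} next to $\|\theta(Y_0)\|_{L^2(B)}$, with $d_z=C\|\Gamma_z\|_{L^2(B)}$. Here $d_z\le C$ and $\sum_zd_z^2\le C|B|$. Since $|B|\ge N$, this norm is $\prec(|B|/N)^{1/2}$. The bound on $\sum\mu_z^2$ is Rosenthal's inequality, and it also controls the volume of $\CS^+\cap B$.
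\end{proof}

The next lemma is where the function $M$ is identified. It says that, for most cells, the influence of $\omega_z$ on $\theta(Y_0)$ is that of a linear source of mass $M(\omega_z)$.

\begin{lemma}\label{lem:cell}
Let $f_z=\theta(Y_0)-\theta(Y^z)-(Z-Z^z)$. Then $|f_z|\le C\mu_z\Gamma_z$ and $\|\one f_z\|_{L^1}\le C\mu_zr^2\delta_z$, where $\delta_z\in[0,1]$ does not depend on $\omega_z$. For every box $B$ of size $2\ell_0$,
\[
\sum_{z\in B}\delta_z\prec N^{-1/100}|B| .
\]
\end{lemma}

\begin{proof}
The pointwise bound follows from Lemma~\ref{lem:Y}(d), and it allows $\delta_z=1$. Let $R=N^{1/100}$, write $z=(t_z,\mathbf z)$ and set $t_1=t_z+R^2$. Call $z$ \emph{clean} if $|Y^z|\le R^{-7}$ within distance $2R\log N$ of $z$. Suppose that $z$ is clean, and put $a=\omega_z$, $w=Y_0-Y^z$ and $v=w-(Z-Z^z)$. The times before $t_1$ contribute at most $C\mu_zR^2\log N$ to $\|f_z\|_{L^1}$.

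\smallskip\noindent\emph{Step 1: the state at time $t_1$.} Let $w'=Y'-Y^z$, with $Y'$ as in the proof of Lemma~\ref{lem:Y}(d), and let $u$ be $u^a$ translated by $z$. On the cylinder $\{t_z\le t\le t_1,\ |\x-\mathbf z|\le R\log N\}$ we have $(\LL+V_*)(w'-u)=S$, where $V_*=w'^2+w'u+u^2\ge\frac34w'^2$ and
\[
S=-3Y^zw'^2-3(Y^z)^2w'+mw'-r^{-2}\bigl(\theta(Y^z+w')-\theta(Y^z)\bigr).
\]
Thus $|S|\le CR^{-7}(w'^2+|w'|)\le C\mu_zR^{-7}(1+V_*)$. For $|a|\le1$ the last step uses $|w'|\le|a|$. By Lemma~\ref{lem:screen}, both $w'/\mu_z$ and $u/\mu_z$ are negligible on and outside the lateral boundary, with Gaussian decay. The maximum principle gives $|w'-u|\le C\mu_zR^{-5}$ in the cylinder. Hence $\|(w'-u)(t_1)\|_{L^1}\le C\mu_z/R$.

We also have $\|(w-w')(t_1)\|_{L^1}\le\|h-h^z\|_{L^1(t\le t_1)}\le C\mu_zR^2r^{-2}$. Recall that $Z-Z^z=M(a)K_r*\one_{Q_z}$. Together with \eqref{e:relax}, these bounds give
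\[
\|v(t_1)\|_{L^1}\le C\mu_z/R .
\]

\smallskip\noindent\emph{Step 2: later times.} For $t\ge t_1$,
\[
(\LL+r^{-2})v=-\bigl(Y_0^3-(Y^z)^3\bigr)+mw+r^{-2}\bigl(w-\theta(Y_0)+\theta(Y^z)\bigr),
\]
and $|w|\le C\mu_z\Gamma_z\le\frac12$. The last bracket vanishes unless $|Y^z|\ge\frac12$, so it is at most $C\mu_z\Gamma_zq^z$. Outside $\CS^z$ the first term is at most $C\mu_z\Gamma_z(q^z+\Gamma_z^2)$.

On a cell $Q\subset\CS^z$ the first term is at most $CV|w|$, with $V$ as in \eqref{e:diss}. We test the inequality $\LL|w|+V|w|\le|h-h^z|$ against a bump that equals one on $Q$ and is supported in $Q^+$. This gives $\int_QV|w|\le C\mu_z\int_{Q^+}\Gamma_z$, however large $Y^z$ is on $Q$.

Since $G^{r^{-2}}$ has integral $r^2$ and $\int_{t\ge t_1-2}\Gamma_z^3\le CR^{-4}$, the $L^1$ norm of $v$ over $t\ge t_1$ is at most $C\mu_zr^2\delta_z'$, where
\[
\delta_z'=R^{-1}+r^2|m|+\int_{t\ge t_1-2}\Gamma_z\,q^z .
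\]
The same bound holds for $f_z$, because $f_z-v$ is minus the last bracket above. So we may take $\delta_z=1\wedge(\delta_z'+\one_{z\text{ not clean}})$.

\smallskip\noindent\emph{Step 3: summation.} By Lemma~\ref{lem:Y}(d), $q^z\le C(q+\Gamma_z^2)$. By Lemma~\ref{lem:dilute}, the average of $\delta_z'$ over $B$ is then $\prec R^{-1}+N^{-1/40}+r^2/N\le CR^{-1}$.

If $z$ is not clean, then either $\mu_z\ge cR^{-7}$, or $|Y_0(x)|\ge R^{-7}/2$ at some $x$ within distance $2R\log N$ of $z$. If this $x$ is not in $\CS^+$, then $Y_0$ and $\LL Y_0$ are bounded near $x$, so $Y_0$ is uniformly $\frac12$-H\"older there. In both cases the integral of $q$ over a unit box around $x$ is at least $cR^{-84}$. By Lemma~\ref{lem:dilute}, the proportion of cells in $B$ that are not clean is $\prec R^{89}/N\le R^{-1}$.
\end{proof}

\begin{proposition}\label{prop:E}
The forces $\EE^{(n)}$ satisfy Assumption~\ref{ass}.
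\end{proposition}

\begin{proof}
Let $n\ge1$ and $\|\varphi\|_\infty\le1/r$. Consider the function $s\mapsto r^3(\EE^{\rm loc}[s\varphi]-\EE^{\rm loc}[0])(x)$ on $[-1,1]$. By Lemma~\ref{lem:Y}, it is bounded by $C(\Pi(x)+N^{-1})$ and all of its derivatives are bounded. Interpolating between orders $0$ and $2n$, and polarizing, we obtain
\[
|\EE^{(n)}[\varphi_1,\dots,\varphi_n]|\le Cr^{-3}(\Pi+N^{-1})^{1/2}\qquad\text{for }\|\varphi_i\|_\infty\le1/r .
\]
By Lemma~\ref{lem:dilute}, the average of $\Pi$ over a box of size $\ell_0$ is $\prec rN^{-1/2}+r^2N^{-1}\le CN^{-1/10}$. Every test function in the definition of $\|\cdot\|_{(0)}$ has $L^{3/2}$ norm at most $C\ell_0^{4/3}$. Since $\Pi\le1$, H\"older's inequality gives $\|\EE^{(n)}\|_{(0)}\prec N^{-1/30}$.

Now let $n=0$. Lemma~\ref{lem:couple} takes care of $\rho_r*(\xi-W)$, and by Lemma~\ref{lem:Y}(c) we may work with $Y_0$. Let $\chi$ be deterministic, supported in the slab and within distance $\ell_0$ of a point $x$, with $|\chi(y)|\le|x-y|^{-3}$. We claim that
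\begin{equation}\label{e:E0}
\langle\theta(Y_0)-Z,\chi\rangle\prec\eta\,N^{-1/2}r^{3/2}.
\end{equation}
This variable is centred, and setting $\omega_z$ to zero changes it by $\langle f_z,\chi\rangle$. By the pointwise bound on $f_z$, this change is at most $C\mu_z$, and it is $\mu_z$ times a negligible quantity if $|z-x|\ge2\ell_0$.

For the other $z$, split $\chi$ at distance $r'=rN^{-1/900}$ from $x$. The inner part contributes at most $C\mu_z\min\{(1+|x-z|)^{-1},r'^2|x-z|^{-3}\}$. The outer part contributes at most $C\mu_zr'^{-3}r^2\delta_z$. So Lemma~\ref{lem:conc} applies with $d_z\le C$ and
\[
\sum_zd_z^2\prec r'^3+r'^{-6}r^{9}N^{-1/100}\le Cr^3N^{-1/300}.
\]
Since $N^{-1/2}r^{3/2}\asymp N^{1/10}$, this proves \eqref{e:E0}.

Every test function in the definition of $\|\cdot\|_{(0)}$, restricted to the slab, is $C\ell_0$ times such a $\chi$. We take the supremum over the smooth ones by Fourier expansion. For the functions $G_0(x-\cdot)$ we use a polynomially fine net of points $x$, which suffices because $|\theta(Y_0)-Z|\le Cr^2$. As $\ell_0r^{-2}N^{-1/2}r^{3/2}\prec g_0$, we conclude that $\|\EE^{(0)}\|_{(0)}\prec\eta g_0$.
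\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1: the mass.} For each $m$ with $|m|\le N^{-1/40}r^{-2}$, Proposition~\ref{prop:E} and Theorem~\ref{thm:flow} provide constants $m_{k,e}$. They are expectations of polynomials in the $\EE^{(n)}$ and $\bar\xi$, so they are continuous in $m$. They do not depend on $T$ or $\Phi_0$. Since $\bar m+\sum m_{k,e}\prec N^{-1/30}r^{-2}$, for large $N$ the intermediate value theorem gives a solution of
\[
m=\bar m+\sum_{k,e}m_{k,e}.
\]
This is our $m_N$. With this choice $F[\psi]$ equals $\bar\xi-\psi^3+m\psi+\EE[\psi]$ on the slab, up to the error in \eqref{e:taylor}.

\smallskip\noindent\emph{Step 2: Gaussian barriers.} Let $b_N=N^{-1/2000}$, and let $\bar U^\pm$ solve
\[
\LL\bar U^\pm=\bar F[\bar U^\pm]\pm b_NN^{-3},\qquad\bar U^\pm(0)=U(0).
\]
Put $\bar\Phi^\pm(t,\x)=N\bar U^\pm(N^2t,N\x)$. After the microscopic time $r^2$, the noise $\bar\xi$ no longer feels the restriction of $W$ to positive times. From then on $\bar\Phi^\pm$ solves \eqref{e:gauss} with $\epsilon=r/N$ and $\varkappa_\epsilon^2=N\sigma^2$.

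For $t\le r^2$ we have $G*\bar\xi\prec N^{-7/10}$, and therefore $\bar U^\pm-e^{t\Delta}U(0)-G*\bar\xi\prec N^{-13/10}$. For these times the spatial averages of the Gaussian field $G*\bar\xi$ at a scale $\ell\ge r$ are $\prec N^{-1/2}r\ell^{-3/2}$. So its rescaling tends to zero in $\mathcal C^{-3/5}$, uniformly in $t\le r^2$. Theorem~\ref{thm:gauss}, applied from time $r^2$, shows that
\begin{equation}\label{e:barconv}
(\bar\Phi^-,\bar\Phi^+)\to(\Phi^\varkappa,\Phi^\varkappa)\quad\text{in law in }C([0,T],\mathcal C^{-3/5})^2 .
\end{equation}
In the rest of the proof we work on the event, of probability tending to one, on which the norms of $\bar\Phi^\pm$ and the variable $\Lambda$ of Proposition~\ref{prop:approx} are at most $N^{\kappa}$, with $\kappa=10^{-6}$.

\smallskip\noindent\emph{Step 3: the effective equation.} Fix a sign. Let $\varphi^0=e^{t\Delta}U(0)\pm N^{-4}t$ on the slab, extended smoothly so that $|\varphi^0|_L\le CL/N$. Consider
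\[
\varphi=\varphi^0+G*\rho_L*\FF[\varphi].
\]
The map $\varphi\mapsto\rho_L*\FF[\varphi]$ is causal, smoothing, and locally Lipschitz for $|\cdot|_L$. So this Volterra equation can be solved for as long as $|\varphi|_L$ stays bounded. Let $t_*\le TN^2$ be the largest time up to which $|\varphi|_L\le\gamma$. Extend $\varphi$ beyond $t_*$ with $|\varphi|_L\le C_0\gamma$, and define $\psi$ and $\bar\psi$ as in Proposition~\ref{prop:approx}. Both equal $U(0)$ at time $0$. On $(0,t_*)$, by \eqref{e:approx2},
\begin{align}
\LL\psi&=\FF[\varphi]\pm N^{-4}=F[\psi]\pm N^{-4}+O(N^{-5}),\label{e:psi}\\
\LL\bar\psi&=\bar F[\bar\psi]+\rho_L*(\FF-\bar\FF)[\varphi]+O(N^{-4}).\notag
\end{align}
By \eqref{e:approx1}, the error in the second line is at most $CN^\kappa\eta L^{-3}$, which is smaller than $b_NN^{-3}$. The comparison principle gives
\begin{equation}\label{e:sand1}
\bar U^-\le\bar\psi\le\bar U^+\qquad\text{on }[0,t_*].
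\end{equation}

The function $\bar\psi-\varphi^0$ vanishes for negative times. From $G=K_L+G*\rho_L$ we get
\[
\varphi-\varphi^0=\rho_L*(\bar\psi-\varphi^0)+\rho_L*K_L*(\FF-\bar\FF)[\varphi].
\]
Write $\bar\psi=\bar U^-+(\bar\psi-\bar U^-)$. By \eqref{e:sand1} the second summand lies between $0$ and $\bar U^+-\bar U^-$. Each $|\partial^k\rho_L|$ is dominated by a smooth nonnegative bump at scale $L$. The $\mathcal C^{-3/5}$ bounds on $\bar\Phi^\pm$ therefore give, up to time $t_*$,
\[
|\varphi|_L\le CN^\kappa\bigl((L/N)^{2/5}+\eta\bigr)\le\gamma/2 .
\]
Hence $t_*=TN^2$.

\smallskip\noindent\emph{Step 4: comparison with $U$.} Write $\psi^\pm$ and $\bar\psi^\pm$ for the functions obtained from the two signs. By \eqref{e:psi}, \eqref{e:taylor}, \eqref{e:approx1} and \eqref{e:split}, the function $U^+=\psi^++Y[\psi^+]$ is a supersolution of \eqref{e:micro}, and $U^-=\psi^-+Y[\psi^-]$ is a subsolution. Therefore
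\begin{equation}\label{e:sand2}
\vartheta(U^-)\le\vartheta(U)\le\vartheta(U^+)\qquad\text{on }[0,TN^2].
\end{equation}
Fix a nonnegative $\chi\in C_c^\infty((0,T)\times\T^3)$ and write $\langle f\rangle=N\int f(N^2t,N\x)\chi(t,\x)\,dt\,d\x$. We show that $\langle\vartheta(U^\pm)\rangle-\langle\bar\psi^\pm\rangle\to0$ in probability, dropping the sign from the notation.

First, $|\langle\psi-\bar\psi\rangle|\le CN^\kappa\eta N/L\to0$ by \eqref{e:approx1}. In particular $\langle\psi\rangle$ is tight.

Second, by \eqref{e:psi},
\[
\theta(Y[\psi])=r^2\bigl(\LL\psi+\psi^3-m\psi+h+O(N^{-4})\bigr).
\]
We have $|\langle r^2\LL\psi\rangle|\le Cr^2N^{-1}\|\psi\|_\infty$ and $|\langle r^2\psi^3\rangle|\le Cr^2N\|\psi\|_\infty^3$, and both tend to zero by \eqref{e:approx1}. Moreover $r^2m\to0$, and $\langle r^2h\rangle$ is centred with variance $O(r^4N^{-4})$. So $\langle\theta(Y[\psi])\rangle\to0$.

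Third, since $|\psi|+|Y[\psi]-Y_0|\le C/r$,
\[
\vartheta(\psi+Y[\psi])=\psi+\theta(Y[\psi])+(\vartheta-\theta)(Y_0)+O\bigl(r^{-1}\one_{|Y_0|\ge1/2}\bigr).
\]
By Lemma~\ref{lem:dilute}, $\mathbf P(|Y_0(x)|\ge\frac12)\le C/N$, so the last term contributes $O(1/r)$ in $L^1$. In the term before it we may replace $Y_0$ by $Y^{\rm loc}[0]$. The resulting field is centred and has range of dependence $C\ell_0$. Its second moment is bounded: this is clear if $\vartheta$ is bounded, and it follows from Lemma~\ref{lem:Y}(a) if $\vartheta(u)=u$ and $\sup_N\E|\omega_0|^{2/3}<\infty$. Its pairing therefore has variance $O(N^2\ell_0^5N^{-5})$, which tends to zero.

Together with \eqref{e:barconv}, \eqref{e:sand1} and \eqref{e:sand2}, this shows that $\langle\vartheta(U)\rangle-\langle\bar U^+\rangle\to0$ in probability. Every test function is a difference of two nonnegative ones, so the theorem follows from \eqref{e:barconv}.
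\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By Lemma~\ref{lem:M}, the map $\lambda\mapsto\E M(\lambda\omega^*)^2$ is continuous and nondecreasing, vanishes at $0$ and is positive for $\lambda>0$. So for large $N$ it takes the value $\varkappa^2/N$, at some $\lambda_N\to0$. The first item follows from $|M(a)|\le|a|$, $M(a)\sim a$ and dominated convergence. For the other two, write
\[
\lambda^{-\alpha}\E M(\lambda\omega^*)^2=\int_0^\infty\lambda^{-\alpha}\,\mathbf P(|\omega^*|>a/\lambda)\,d(M^2)(a).
\]
The integrand is at most $Ca^{-\alpha}$, which is integrable against $d(M^2)$ because $|M|\asymp\mu$. In the second item it converges to $a^{-\alpha}$, and an integration by parts gives the formula for $\varkappa$. In the third item $N\lambda_N^\alpha=N^{2\alpha-4}\to0$.
\end{proof}

\appendix
\section{Maximum principles and concentration}

Functions that vanish at time zero are extended by zero to negative times.

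\begin{lemma}\label{lem:max}
\begin{itemize}
\item[(a)] Let $B\ge0$, and suppose that $\LL w\le B-cw^3$ wherever $w>0$ in the cylinder $\{(s,\mathbf y):t-1<s\le t,\ |\mathbf y-\x|<1\}$. Then $w(t,\x)\le C(1+B^{1/3})$, where $C$ depends only on $c$.
\item[(b)] Let $A$ be a union of cells and $\alpha\in[0,1]$. Suppose that $w$ is bounded and continuous, $w(0)=0$, $w\le1$ on $A$, and $(\LL+\alpha)w\le0$ outside $A$. Then $w\le CG^\alpha*\one_{A^+}$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) is the Keller--Osserman bound. For large $C$, the function
\[
C\bigl(B^{1/3}+(1-|\mathbf y-\x|^2)^{-1}+(1-t+s)^{-1/2}\bigr)
\]
is a supersolution, and it is infinite on the parabolic boundary of the cylinder. For (b), the function $G^\alpha*\one_{A^+}$ is a nonnegative supersolution and is bounded below by a positive constant on the closure of $A$.
\end{proof}

\begin{lemma}\label{lem:conc}
Let $X$ be a bounded function of finitely many $\omega_z$, where $\E\mu_z^2\le C/N$. Suppose that $|X-X^z|\le\mu_zd_z$, where $d_z$ does not depend on $\omega_z$ and $0\le d_z\le d$ for a constant $d$. Then, for $p\ge2$,
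\[
\|X-\E X\|_{L^p}\le C_p\Bigl(\Bigl\|N^{-1}\sum_zd_z^2\Bigr\|_{L^{p/2}}^{1/2}+d\Bigr).
\]
For $p=2$ the term $d$ can be omitted.
\end{lemma}

\begin{proof}
Enumerate the cells and let $(\mathcal F_z)$ be the corresponding filtration. The martingale increment of $X$ at $z$ is that of $X-X^z$, so it is bounded by $(\mu_z+\E\mu_z)\,\E[d_z\,|\,\mathcal F_{z-1}]$. Thus the increments are at most $2d$, and their conditional variances are at most $CN^{-1}\E[d_z^2\,|\,\mathcal F_{z-1}]$. This proves the case $p=2$. For general $p$ use the martingale Rosenthal inequality, together with the bound $\|\sum\E[X_z|\mathcal F_{z-1}]\|_{L^{p/2}}\le C_p\|\sum X_z\|_{L^{p/2}}$ for $X_z\ge0$; see \cite[Sections~20--21]{Bur73}.
\end{proof}

\begin{thebibliography}{LOTT24}

\bibitem[BCL23]{BCL23} Q.~Berger, C.~Chong, H.~Lacoin. The stochastic heat equation with multiplicative L\'evy noise: existence, moments, and intermittency. \emph{Comm. Math. Phys.} 402 (2023).

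\bibitem[BF83]{BF83} H.~Brezis, A.~Friedman. Nonlinear parabolic equations involving measures as initial conditions. \emph{J. Math. Pures Appl.} 62 (1983).

\bibitem[Bur73]{Bur73} D.~L.~Burkholder. Distribution function inequalities for martingales. \emph{Ann. Probab.} 1 (1973).

\bibitem[CF24]{CF24} A.~Chandra, L.~Ferdinand. A flow approach to the generalized KPZ equation. arXiv:2402.03101.

\bibitem[CGS11]{CGS11} L.~H.~Y.~Chen, L.~Goldstein, Q.-M.~Shao. \emph{Normal Approximation by Stein's Method}. Springer, 2011.

\bibitem[CH16]{CH16} A.~Chandra, M.~Hairer. An analytic BPHZ theorem for regularity structures. arXiv:1612.08138.

\bibitem[CS17]{CS17} A.~Chandra, H.~Shen. Moment bounds for SPDEs with non-Gaussian fields and application to the Wong--Zakai problem. \emph{Electron. J. Probab.} 22 (2017).

\bibitem[Duc21]{Duc21} P.~Duch. Flow equation approach to singular stochastic PDEs. arXiv:2109.11380.

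\bibitem[DZ16]{DZ16} P.~S.~Dey, N.~Zygouras. High temperature limits for $(1+1)$-dimensional directed polymer with heavy-tailed disorder. \emph{Ann. Probab.} 44 (2016).

\bibitem[FG19]{FG19} M.~Furlan, M.~Gubinelli. Weak universality for a class of 3d stochastic reaction-diffusion models. \emph{Probab. Theory Related Fields} 173 (2019).

\bibitem[GT26]{GT26} S.~Gabriel, M.~Tempelmayr. Weak universality for stochastic reaction-diffusion models with long-range correlated noise. arXiv:2605.28677.

\bibitem[GV84]{GV84} A.~Gmira, L.~V\'eron. Large time behaviour of the solutions of a semilinear parabolic equation in $\R^N$. \emph{J. Differential Equations} 53 (1984).

\bibitem[Hai14]{Hai14} M.~Hairer. A theory of regularity structures. \emph{Invent. Math.} 198 (2014).

\bibitem[HP15]{HP15} M.~Hairer, \'E.~Pardoux. A Wong--Zakai theorem for stochastic PDEs. \emph{J. Math. Soc. Japan} 67 (2015).

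\bibitem[HS17]{HS17} M.~Hairer, H.~Shen. A central limit theorem for the KPZ equation. \emph{Ann. Probab.} 45 (2017).

\bibitem[HSt24]{HSt24} M.~Hairer, R.~Steele. The BPHZ theorem for regularity structures via the spectral gap inequality. \emph{Arch. Ration. Mech. Anal.} 248 (2024).

\bibitem[HX18]{HX18} M.~Hairer, W.~Xu. Large-scale behavior of three-dimensional continuous phase coexistence models. \emph{Comm. Pure Appl. Math.} 71 (2018).

\bibitem[Kup16]{Kup16} A.~Kupiainen. Renormalization group and stochastic PDEs. \emph{Ann. Henri Poincar\'e} 17 (2016).

\bibitem[LOTT24]{LOTT24} P.~Linares, F.~Otto, M.~Tempelmayr, P.~Tsatsoulis. A diagram-free approach to the stochastic estimates in regularity structures. \emph{Invent. Math.} 237 (2024).

\bibitem[MoW20]{MoW20} A.~Moinat, H.~Weber. Space-time localisation for the dynamic $\Phi^4_3$ model. \emph{Comm. Pure Appl. Math.} 73 (2020).

\bibitem[MW17]{MW17} J.-C.~Mourrat, H.~Weber. The dynamic $\Phi^4_3$ model comes down from infinity. \emph{Comm. Math. Phys.} 356 (2017).

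\bibitem[SX18]{SX18} H.~Shen, W.~Xu. Weak universality of dynamical $\Phi^4_3$: non-Gaussian noise. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 6 (2018).

\end{thebibliography}

\end{document}
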